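\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\bk}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Detecting virtually polycyclic splittings\\ in finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that computes the JSJ decomposition of a finitely presented group over virtually polycyclic subgroups of Hirsch length at most $n$, for any $n\le\infty$. It requires that virtually polycyclic subgroups can be recognized and presented, and that they satisfy the ascending chain condition. It needs neither acylindricity nor hyperbolicity, and 2-torsion is allowed. It applies to every finitely presented subgroup of $\GL_d(\Z)$, of a mapping class group, of $\mathrm{Out}(F_r)$, or of a CAT(0) group. In contrast, we show that splitting over an abelian subgroup is undecidable for finitely presented subgroups of $\GL_d(\Z)$.
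\end{abstract}

\section{Introduction}

The splittings of a finitely presented group over virtually polycyclic (VPC) subgroups are organized by its JSJ decomposition \cite{RS,DS,FP,GL}. Existence is proved by an accessibility argument, which does not tell us how to find the decomposition, or even whether the group splits. Our main result, Theorem~\ref{thm:main}, is an algorithm for both problems. We begin with its principal application.

\begin{mainthm}\label{thm:appl}
Let $\Gamma$ be $\GL_d(\Z)$, the mapping class group of a closed orientable surface, $\mathrm{Out}(F_r)$, or a group acting properly and cocompactly on a CAT(0) space. There is an algorithm that takes a finite presentation of a subgroup $G\le\Gamma$, with the generators given as elements of $\Gamma$, and a number $n\in\{0,1,\dots,\infty\}$. It decides whether $G$ splits over a VPC subgroup of Hirsch length at most $n$, and it outputs a JSJ decomposition of $G$ over these subgroups.
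\end{mainthm}

In $\GL_d(\Z)$ every subgroup without non-abelian free subgroups is VPC, so there the theorem accounts for all small splittings. One might expect the narrower class of abelian edge groups to be easier to handle. The opposite is true.

\begin{mainthm}\label{thm:undec}
For some $d$, no algorithm decides whether a subgroup of $\GL_d(\Z)$, given by generating matrices and a finite presentation, splits over an abelian subgroup. The same holds for virtually abelian subgroups. The groups involved can be taken to be fundamental groups of torus bundles over one fixed closed surface.
\end{mainthm}

The closest earlier work is Touikan's \cite{Tou}. For a finitely presented group with solvable word problem and no 2-torsion, he lists a representative of each one-edged $\kappa$-acylindrical geometric splitting, up to automorphism. He deduces algorithms for Grushko decompositions and for elementary splittings of torsion-free relatively hyperbolic groups. JSJ decompositions have been computed for limit groups \cite{KM}, for hyperbolic groups \cite{DGu,Bar}, for toral and other relatively hyperbolic groups \cite{DGr,DT}, and for some graphs of free groups and one-relator groups \cite{SK,GKL}. These results rest on negative curvature, on acylindricity, or on the combinatorics of a special family. The splittings in Theorem~\ref{thm:appl} can be as far from acylindrical as those of $\Z^k\rtimes\pi_1(\Sigma)$, where an infinite normal subgroup fixes the whole tree.

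Theorem~\ref{thm:undec} comes from showing that one cannot decide whether an explicit unipotent representation of a surface group kills an essential simple closed curve. Irmer \cite{Irm} proved the corresponding undecidability for general normal subgroups of surface groups, where membership can itself be undecidable.

\subsection{Outline of the paper}

The rest of this section fixes terminology, states Theorem~\ref{thm:main}, deduces Theorem~\ref{thm:appl} from it, and proves Theorem~\ref{thm:undec}.

In Section~\ref{sec:length} we obtain finite certificates that a group does not split. We describe a compact set of length functions by a recursively enumerable system of piecewise linear inequalities. If the set is empty, linear programming eventually says so. The ingredients are the compactness of length functions \cite{CM}, the commutator estimate familiar from \cite{Pau}, and Guirardel's approximation theorem \cite{Gui}.

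In Section~\ref{sec:terminal} we show that a single splitting whose vertex groups carry such certificates collapses to the JSJ decompositions of all ranks. The plan of collapsing a maximal splitting is also used in \cite{Bar}. In Section~\ref{sec:algo} we decide which edges to collapse. An untwisting argument turns this into another question about a compact set of length functions.

\subsection{Trees and JSJ decompositions}\label{sec:defs}

Write $h(C)$ for the Hirsch length of a VPC group $C$. Let $G$ be a finitely presented group and $\cH$ a finite family of finitely generated subgroups. A \emph{tree} for $(G,\cH)$ is a simplicial tree on which $G$ acts without inversions, with VPC edge stabilizers, so that every member of $\cH$ is elliptic. It is an \emph{$n$-tree} if $h(G_e)\le n$ for every edge $e$; thus every tree is an $\infty$-tree. Trees are minimal, except for those that arise from folding or from restricting an action to a subgroup. The pair $(G,\cH)$ is \emph{rigid} if $G$ is elliptic in every tree.

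For a vertex $v$ of a tree $S$, let $\cP_v$ be the following finite family of subgroups of $G_v$. It contains the stabilizer of one edge from each $G_v$-orbit of edges at $v$. In addition, each $H\in\cH$ is assigned one vertex that it fixes, and if that vertex lies in the orbit of $v$ we put the corresponding conjugate of $H$ into $\cP_v$. Any tree for $(G_v,\cP_v)$ can be used to refine $S$ at $v$. The group $G_v$ is finitely presented, since $G$ and the edge groups are.

A tree $S$ \emph{dominates} $T$ if its vertex stabilizers are elliptic in $T$, or equivalently if there is an equivariant map $S\to T$. We always choose such maps to send vertices to vertices and edges to geodesics. An edge is \emph{collapsible} if its endpoints lie in different orbits and one of them has the same stabilizer as the edge. Collapsing an orbit of edges preserves the set of elliptic subgroups exactly when the edges are collapsible. A tree is \emph{reduced} if it has no collapsible edge.

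\begin{lem}\label{lem:reduced}
If $S$ is reduced and $S$, $T$ dominate each other, then every edge stabilizer of $S$ fixes an edge of $T$.
\end{lem}

\begin{proof}
Suppose that a map $S\to T$ sends an edge to a point. The tree obtained by collapsing the orbit of that edge dominates $T$, and hence $S$. So the edge is collapsible.
\end{proof}

A subgroup is \emph{$n$-universally elliptic} if it is elliptic in every $n$-tree, and the same term is used for a tree all of whose edge stabilizers are. A \emph{JSJ $n$-tree} is an $n$-universally elliptic $n$-tree that dominates all other such trees. One of its vertices is \emph{flexible} if the stabilizer is not $n$-universally elliptic. We omit $n$ when $n=\infty$.

We use the following results. Part (3) is due to Fujiwara and Papasoglu \cite{FP}. We quote all three in the form given by Guirardel and Levitt \cite[Proposition 2.2, Theorem 2.20, Sections 5 and 6]{GL}. The class of VPC groups satisfies their stability condition.

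\begin{thm}\label{thm:jsj}
Let $G$ and $\cH$ be as above.
\begin{enumerate}
\item[(1)] JSJ $n$-trees exist for every $n\le\infty$.
\item[(2)] If the edge stabilizers of $J$ are elliptic in $T$, then $J$ has a refinement that dominates $T$. It is obtained by replacing each vertex $v$ for which $G_v$ is not elliptic in $T$ by the minimal $G_v$-subtree of $T$.
\item[(3)] If $v$ is a flexible vertex of a JSJ tree, then $G_v$ is VPC or \emph{QH}. In the QH case there is an exact sequence
\[1\to F\to G_v\to\pi_1(\Sigma)\to1,\]
where $F$ is VPC and $\Sigma$ is a compact hyperbolic $2$-orbifold. Each member of $\cP_v$ has finite image or maps into a boundary subgroup. Whenever $G_v$ is not elliptic in a tree, its minimal subtree is dual to a family of disjoint essential simple closed geodesics of $\Sigma$.
\end{enumerate}
\end{thm}

We also use the basic facts about such geodesics from \cite[Section 5.1]{GL}. The group $F$ acts trivially on a dual tree, and the edge stabilizers are extensions of $\Z$ or $D_\infty$ by $F$. The edge group of a geodesic is non-elliptic in the tree dual to another geodesic exactly when the two cross. Every essential simple closed geodesic is crossed by another one. By cutting $\Sigma$, we see that each member of a disjoint family is crossed by a simple geodesic that misses the other members.

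A non-elliptic VPC group has a line as its minimal subtree. So in both cases of (3) there is a number $k(v)$ with the following property:
\begin{equation}\label{eq:type}
\parbox{0.82\textwidth}{whenever $G_v$ is not elliptic in a tree, the stabilizer in $G_v$ of each edge of its minimal subtree has Hirsch length $k(v)$.}
\end{equation}
Indeed, $k(v)=h(F)+1$ in the QH case, and $k(v)=h(G_v)-1$ in the VPC case.

\subsection{The main result}

\begin{defn}
A countable group is \emph{tame} if it has no infinite strictly ascending chain of VPC subgroups. Equivalently, each of its locally VPC subgroups is VPC.

A \emph{polycyclic oracle} for a finitely generated group takes a finite tuple of words and decides whether they generate a VPC subgroup. If they do, it returns a finite presentation of that subgroup on the given tuple.
\end{defn}

\begin{mainthm}\label{thm:main}
There is an algorithm with the following input: a finite presentation of a tame group $G$, a polycyclic oracle for $G$, finite generating sets for a finite family $\cH$ of subgroups, and a number $n\le\infty$. It outputs the graph of groups of a JSJ $n$-tree for $(G,\cH)$, with finite presentations of its vertex and edge groups, and it marks the flexible vertices. In particular, it decides whether $G$ splits relative to $\cH$ over a VPC subgroup of Hirsch length at most $n$.
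\end{mainthm}

Some way of recognizing VPC subgroups is unavoidable. Let $H\le G$ be finitely generated and let $R=\mathrm{SL}_3(\Z)$. Since $R$ has property (FA) and is not VPC, it fixes a unique vertex in any tree. Hence the finitely presented group $(G\times R)*_H(H\times R)$ splits over a VPC subgroup if and only if $H$ is VPC.

Tameness is used only to prove termination: any answer that the algorithm gives is correct without it. We do not know whether it can be dropped. Our certificates fail for $\Z[1/6]\rtimes\Z^2$, where the generators of $\Z^2$ act by $2$ and $3$. This group has no VPC splitting, but its actions on a line satisfy all the inequalities of Section~\ref{sec:length}. In particular, Theorem~\ref{thm:main} does not contain the Grushko algorithm of \cite{Tou}, which needs no chain condition.

\subsection{Linear groups, CAT(0) groups and mapping class groups}

Tameness and polycyclic oracles pass to subgroups, so it is enough to find them for $\Gamma$. Write $\tau(g)=\lim |g^j|/j$ for stable word length.

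\begin{lem}\label{lem:oracle}
Let $\Gamma$ be finitely generated with solvable word problem. Suppose that there is an integer $m$ such that
\begin{enumerate}
\item[(a)] every VPC subgroup has a free abelian subgroup of rank at most $m$ and index at most $m$, and
\item[(b)] $\tau(g)\ge 1/m$ for every $g$ of infinite order.
\end{enumerate}
Then $\Gamma$ is tame and has a polycyclic oracle.
\end{lem}

\begin{proof}
On an abelian subgroup $A$ the function $\tau$ is homogeneous and subadditive, so it defines a seminorm on $A\otimes\R$.

By (a) and K\"onig's lemma, an ascending union of VPC subgroups has a torsion-free abelian subgroup $A$ of finite rank and finite index. By (b), $A$ is discrete in $A\otimes\R$, and so it is finitely generated. This proves tameness.

A finite set $X$ generates a VPC group if and only if some subgroup of index at most $m$ in the free group on $X$ has abelian image in $\Gamma$. There are finitely many such subgroups, so this is decidable.

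To find presentations, consider commuting elements $g_1,\dots,g_s$ of length at most $\lambda$ that generate a group of rank less than $s$. Its torsion subgroup has order at most $m$. By (b) and a volume comparison, it has at most $m(2m\rho+1)^{s-1}$ elements with $\tau\le\rho$. So the $g_i$ satisfy a non-trivial relation with exponents at most $N$ in absolute value as soon as
\[(N+1)^s>m(2msN\lambda+1)^{s-1}.\]
Thus we can decide whether commuting elements are independent. Applying this to subsets, we can find a finite index sublattice of the lattice of relations among any commuting elements. The remaining relations are found by testing finitely many torsion classes with the word problem. This gives presentations of finitely generated abelian subgroups and decides membership in them. Presentations of their finite index overgroups follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:appl}, given Theorem~\ref{thm:main}]
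By the Tits alternative and Mal'cev's theorem \cite{Seg}, a subgroup of $\GL_d(\Z)$ without non-abelian free subgroups is VPC. Hence $\GL_d(\Z)$ is tame. Virtual solvability of a finitely generated subgroup is decidable \cite{DFO}, and presentations of VPC subgroups are computable \cite{BCRS,AE}.

The other groups have solvable word problem and finite subgroups of bounded order, and their VPC subgroups are virtually abelian of bounded rank. See \cite{BLM} for mapping class groups, \cite{BFH} for $\mathrm{Out}(F_r)$, and \cite{BH} for CAT(0) groups. Together with Minkowski's bound on finite subgroups of $\GL_k(\Z)$, this gives (a). Condition (b) is proved in \cite{AHPZ}, \cite{Ali} and \cite[Chapter II.6]{BH} respectively. So Lemma~\ref{lem:oracle} applies.
\end{proof}

\subsection{Abelian splittings cannot be detected}

\begin{lem}\label{lem:idem}
For some $g\ge2$, no algorithm decides whether a given linear subspace $W\le M_g(\Q)$ containing $I$ contains an integral idempotent other than $0$ and $I$.
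\end{lem}

\begin{proof}
By introducing new variables, any Diophantine equation can be rewritten as a system
\[z_j+x_jy_j=0\quad(1\le j\le r),\qquad L_i(x,y,z)=c_i\quad(1\le i\le r'),\]
where the $L_i$ are linear forms. By Matiyasevich's theorem \cite{Mat}, solvability in integers is undecidable even for a fixed $r$. Let $g=3r$, and let $W$ consist of the block diagonal matrices with blocks
\[\begin{pmatrix}t&x_j&z_j\\0&s&y_j\\0&0&t\end{pmatrix},\qquad\text{subject to }L_i(x,y,z)=c_i(t-s).\]
Then $I\in W$. If $P\in W$ is an idempotent other than $0$ and $I$, then $\{t,s\}=\{0,1\}$. Replacing $P$ by $I-P$ if necessary, we may assume that $t=1$ and $s=0$. For these values the $j$th block is idempotent exactly when $z_j+x_jy_j=0$. So $W$ contains a non-trivial integral idempotent if and only if the system has an integer solution.
\end{proof}

Let $\Sigma$ be the closed orientable surface of genus $g$. Let $a_i,b_i$ be the standard generators of $\pi=\pi_1(\Sigma)$, and let $H=H_1(\Sigma;\Z)$.

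\begin{prop}\label{prop:loop}
For some $N$, no algorithm decides whether the kernel of a given homomorphism from $\pi$ to the unitriangular group $\mathrm{UT}_N(\Z)$ contains an essential simple closed curve.
\end{prop}

\begin{proof}
Identify a matrix $P=(p_{ij})$ with $\sum p_{ij}\,a_i\wedge b_j\in\Lambda^2H\otimes\Q$. Let $W$ be as in Lemma~\ref{lem:idem}. Choose integral alternating forms $\lambda_1,\dots,\lambda_k$ on $H$ whose common kernel in $\Lambda^2H\otimes\Q$ is $W$. By repeating forms we can keep $k$ independent of $W$.

For $\lambda=\lambda_j$, the matrices
\[M(x,s)=\begin{pmatrix}1&\lambda(x,\cdot)&s\\0&I&x\\0&0&1\end{pmatrix}\qquad(x\in H,\ s\in\Z)\]
form a group in which $[M(x,s),M(y,t)]=M(0,2\lambda(x,y))$. Since $I\in W$, we have $\sum\lambda(a_i,b_i)=0$. So $a_i\mapsto M(a_i,0)$, $b_i\mapsto M(b_i,0)$ defines a representation of $\pi$. Let $\rho$ be the direct sum of these $k$ representations.

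A non-separating simple curve is non-zero in $H$, so $\rho$ does not kill it. An essential separating curve $c$ is a product of commutators $\prod[x_i,y_i]$, where the $x_i,y_i$ give a symplectic basis for the homology of one side. Hence $\rho(c)=1$ if and only if $\omega_c=\sum x_i\wedge y_i$ lies in $W$. It remains to show that the matrices of the form $\omega_c$ are exactly the integral idempotents other than $0$ and $I$.

Use the intersection form to regard $x\wedge y$ as the endomorphism $z\mapsto\bk{z,y}x-\bk{z,x}y$. Then $\omega_c$ is the projection onto the homology of one side of $c$ along that of the other side. A matrix $P$ becomes $P\oplus P^{T}$. So if $\omega_c=P$, then $P$ is a non-trivial integral idempotent.

Conversely, such an idempotent has the form $P=UDU^{-1}$, with $U\in\GL_g(\Z)$ and $D$ diagonal. We have $D=\omega_{c_0}$ for a standard curve $c_0$. The symplectic matrix $U\oplus(U^{T})^{-1}$ is induced by a homeomorphism of $\Sigma$, which takes $c_0$ to a curve $c$ with $\omega_c=P$.
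\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undec}]
For $\rho$ as in Proposition~\ref{prop:loop}, let $G=\Z^N\rtimes_\rho\pi$. This is the fundamental group of a torus bundle over $\Sigma$. The sum of its affine representation and a fixed faithful integral representation of $\pi$ embeds it explicitly in a fixed $\GL_d(\Z)$. If $\rho$ kills an essential simple closed curve $c$, then $G$ splits over the abelian group $\Z^N\times\bk c$.

Conversely, suppose that $G$ acts minimally and non-trivially on a simplicial tree with virtually abelian edge stabilizers. It cannot preserve a line, since it contains a non-abelian free group. Therefore the normal subgroup $\Z^N$ is elliptic, and so it acts trivially. By transversality, some edge stabilizer for the resulting action of $\pi$ contains an essential simple closed curve $c$. Then $\Z^N\rtimes\bk c$ is virtually abelian. So the unipotent matrix $\rho(c)$ has finite order, and $\rho(c)=1$.
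\end{proof}

\section{Length functions}\label{sec:length}

From now on $G$ is finitely presented and comes with a polycyclic oracle. Applied to single elements, the oracle solves the word problem.

\subsection{Two estimates}

Consider an isometric action on an $\R$-tree with translation length function $\ell$. For a finite set $Y$ of group elements put
\[\norm Y=\max\{\ell(y),\ \ell(yy'):y,y'\in Y\}.\]

\begin{lem}\label{lem:base}
Some point is moved at most $\norm Y$ by every $y\in Y$. Conversely, if some point is moved at most $R$ by every $y\in Y$, then $\norm Y\le2R$. In particular, $\bk Y$ is elliptic if and only if $\norm Y=0$.
\end{lem}

\begin{proof}
Let $R=\norm Y$. The points moved at most $R$ by $y$ form the closed neighbourhood of radius $(R-\ell(y))/2$ of the axis or fixed set of $y$. If the axes or fixed sets of $y$ and $y'$ are at distance $\delta>0$, then $\ell(y)+\ell(y')+2\delta=\ell(yy')\le R$. So these neighbourhoods meet pairwise, and by Helly's property they have a common point. The converse is the triangle inequality.
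\end{proof}

Call a word in $Y^{\pm1}$ \emph{balanced} if each letter has exponent sum zero.

\begin{lem}\label{lem:comm}
Let $k\ge1$. Suppose that every $y\in Y$ moves both $p$ and $q$ by at most $\varepsilon$, and that $d(p,q)>(2k+4)\varepsilon$. Then the balanced words of length at most $k$ fix a common non-degenerate arc.
\end{lem}

\begin{proof}
Identify $[p,q]$ with $[0,D]$. Each $y\in Y^{\pm1}$ acts on $[2\varepsilon,D-2\varepsilon]$ as a translation along $[0,D]$ by some $t_y$, where $|t_y|\le\varepsilon$ and $t_{y^{-1}}=-t_y$. A word of length at most $k$ therefore acts on $[(k+2)\varepsilon,D-(k+2)\varepsilon]$ by the sum of these translations. For a balanced word the sum is zero.
\end{proof}

\subsection{An effectively compact set}

Let $A\le G$ be generated by a finite set $X$, and let $|\cdot|$ be the associated word length. Put $\Omega=A\times A\times([0,1]\cap\Q)$, with $A$ acting by left multiplication on the first two factors. We abbreviate $(g,g,0)$ to $g$. The triple $(g,h,t)$ will stand for the point a fraction $t$ of the way from $gp$ to $hp$, where $p$ is a base point.

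Introduce a real unknown $d(\omega,\omega')$ for each pair $\omega,\omega'\in\Omega$. Put
\[\ell(g)=\max\{0,\ d(1,g^2)-d(1,g)\},\]
and define $\norm Y$ from $\ell$ as before. We impose the following conditions.

\begin{enumerate}
\item[(K1)] The function $d$ is an $A$-invariant pseudometric that satisfies the four-point inequality for trees.
\item[(K2)] For $\omega=(g,h,t)$ we have $d(g,\omega)=t\,d(g,h)$, $d(\omega,h)=(1-t)\,d(g,h)$ and $d(1,\omega)\le\max\{|g|,|h|\}$.
\item[(K3)] $\norm X=1$.
\item[(K4)] Let $Y\subset A$ be finite and $k\ge1$. If the balanced words in $Y^{\pm1}$ of length at most $k$ generate a subgroup that is not VPC, then for all $\omega,\omega'\in\Omega$
\[d(\omega,\omega')\le(2k+4)\max_{y\in Y}\max\{d(\omega,y\omega),\ d(\omega',y\omega')\}.\]
\end{enumerate}

Let $\cK(A,X)\subset\R^A$ be the set of functions $\ell$ that come from solutions.

\begin{prop}\label{prop:K}
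The set $\cK(A,X)$ has the following properties.
\begin{enumerate}
\item[(1)] It is compact. There is a procedure which takes finitely many non-strict rational inequalities in quantities $\norm Y$, and halts if and only if no $\ell\in\cK(A,X)$ satisfies them.
\item[(2)] If $A$ acts on a simplicial tree with VPC edge stabilizers and is not elliptic, then the length function, rescaled so that $\norm X=1$, lies in $\cK(A,X)$.
\item[(3)] If $G$ is tame, then each $\ell\in\cK(A,X)$ is the length function of an action on an $\R$-tree with VPC arc stabilizers.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By (K1) and (K2), each unknown lies in a computable bounded interval. Each condition is closed and piecewise linear over $\Q$, and involves finitely many unknowns. The oracle lets us enumerate the conditions. By Tychonoff's theorem the solution set is compact. Moreover, a system obtained by adding further closed conditions has no solution if and only if some finite subsystem, together with the bounds on its unknowns, has none. Solvability of a finite subsystem is decidable by linear programming.

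(2) Choose $p$ by Lemma~\ref{lem:base}, and pull the metric back to $\Omega$. Conditions (K1)--(K3) are clear. Condition (K4) follows from Lemma~\ref{lem:comm}, because a subgroup that fixes a non-degenerate arc is VPC.

(3) The metric space associated with $(\Omega,d)$ is $0$-hyperbolic, so it spans an $\R$-tree $T$ on which $A$ acts \cite{Chi}. By (K2) the image of $\Omega$ is dense in $T$, and the translation length function is $\ell$.

Let $D$ be the pointwise stabilizer of a non-degenerate arc. Apply (K4) to finite sets $Y\subset D$ and to points $\omega,\omega'$ close to the ends of the arc. The inequality fails for these points, so the balanced words of any given length generate a VPC group. Hence $[D,D]$ is locally VPC, and by tameness it is VPC. Then $D$ is locally VPC, and by tameness again it is VPC.
\end{proof}

\subsection{From $\R$-trees to splittings}

An action on an $\R$-tree is \emph{stable} if every non-degenerate arc contains a non-degenerate arc all of whose non-degenerate subarcs have the same stabilizer.

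\begin{thm}[Guirardel {\cite[Theorem 1]{Gui}}]\label{thm:gui}
A minimal stable action of a finitely presented group on an $\R$-tree $T$ is a limit of simplicial actions. These can be chosen so that each edge stabilizer has a normal subgroup that fixes an arc of $T$, with finitely generated abelian quotient. In particular, their translation lengths converge to those of $T$.
\end{thm}

We need a relative version. It follows by attaching groups with property (FA), a device we take from \cite{GL}.

\begin{lem}\label{lem:approx}
Suppose that $G$ is tame, that $A=\bk X\le G$ is finitely presented, and that $\cP$ is a finite family of finitely generated subgroups of $A$. Suppose that some $\ell\in\cK(A,X)$ vanishes on the members of $\cP$ and has $\ell(g)>0$. Then $g$ is hyperbolic in some tree for $(A,\cP)$.
\end{lem}

\begin{proof}
Let $T$ be the $\R$-tree given by Proposition~\ref{prop:K}(3). For each $P\in\cP$ choose a point $x_P\in T$ fixed by $P$, and a copy $R_P$ of $\mathrm{SL}_3(\Z)$. Let $\hat A$ be obtained from $A$ by amalgamating $P\times R_P$ along $P$, for every $P\in\cP$. This group is finitely presented.

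Let $\hat T$ be the corresponding graph of actions. It is a tree of copies of $T$, indexed by $\hat A/A$ and glued along translates of the points $x_P$, and $P\times R_P$ fixes $x_P$. Every non-degenerate arc has a non-degenerate subarc inside one copy of $T$, and the stabilizer of this subarc lies in the corresponding conjugate of $A$. Hence arc stabilizers are VPC, and by tameness the action is stable.

Apply Theorem~\ref{thm:gui} to the minimal subtree of $\hat T$. We obtain a simplicial $\hat A$-tree with VPC edge stabilizers in which $g$ is hyperbolic, and we subdivide it to remove inversions. The group $R_P$ has property (FA) and is not VPC, so it fixes exactly one vertex. Since $P$ commutes with $R_P$, it fixes this vertex too. The minimal $A$-subtree is the tree we want.
\end{proof}

\section{Terminal trees}\label{sec:terminal}

The results of this section hold for any finitely presented group $G$.

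\begin{defn}
A tree $S$ for $(G,\cH)$ is \emph{terminal} if it is reduced and $(G_v,\cP_v)$ is rigid for every vertex $v$.
\end{defn}

\subsection{Existence and maximality}

\begin{prop}\label{prop:exist}
A terminal tree exists.
\end{prop}

\begin{proof}
Refine a JSJ tree $J$ to a tree $\hat J$ as follows. At a flexible QH vertex, use the tree dual to a maximal family $\cL$ of disjoint essential simple closed geodesics. At a flexible VPC vertex, use any line $\Lambda$ that occurs as its minimal subtree in some tree.

We claim that if $T$ dominates $\hat J$, then $\hat J$ dominates $T$. Let $V$ be a vertex stabilizer of $\hat J$, lying over the vertex $v$ of $J$. We may assume that $G_v$ is not elliptic in $T$. Let $T_v$ be its minimal subtree. The edge stabilizers of $T_v$ are elliptic in $\hat J$.

If $G_v$ is QH, then $T_v$ is dual to geodesics that do not cross $\cL$. By maximality they belong to $\cL$, so $V$ is elliptic in $T_v$.

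If $G_v$ is VPC, then the kernel of its action on the line $T_v$ is elliptic in $\Lambda$, so it is virtually contained in the kernel of the action on $\Lambda$. These two kernels have the same Hirsch length, so they are commensurable. The second has index at most $2$ in $V$. Again $V$ is elliptic in $T_v$, and the claim is proved.

Now collapse collapsible edges of $\hat J$ until a reduced tree $S$ is obtained. The claim holds for $S$ as well. If some $(G_v,\cP_v)$ were not rigid, then refining $S$ at $v$ would contradict it.
\end{proof}

\begin{prop}\label{prop:max}
If $S$ is terminal and $T$ dominates $S$, then $S$ dominates $T$.
\end{prop}

\begin{proof}
Subdivide $T$ so that a map $T\to S$ becomes simplicial, and call the result $T_0$. Let $T_1$ be obtained by collapsing the edges that are sent to points. The edge stabilizers of $S$ are finitely generated. So by the folding theorem of Bestvina and Feighn \cite[Section 2]{BF}, the map $T_1\to S$ is a finite composition of folds
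\[T_1\to T_2\to\dots\to T_k=S.\]
Each $T_i$ has VPC edge stabilizers, and the members of $\cH$ are elliptic in it.

Every edge stabilizer of $T_{i+1}$ is elliptic in $T_i$. This is clear for $i=0$. For a fold, there are no inversions, so the edges of $T_i$ that are identified to a single edge all share one endpoint. The stabilizer of the new edge fixes this endpoint.

We show by descending induction that $S$ dominates $T_i$. Suppose that $S$ dominates $T_{i+1}$. Since $T_{i+1}$ also dominates $S$, Lemma~\ref{lem:reduced} shows that every edge stabilizer of $S$ fixes an edge of $T_{i+1}$. It is therefore elliptic in $T_i$. Thus the members of each family $\cP_v$ are elliptic in $T_i$. By rigidity, so is each vertex stabilizer $G_v$ of $S$.
\end{proof}

\subsection{Reading off the JSJ trees}

Fix a terminal tree $S$. Let $J$ be obtained from $S$ by collapsing the edges whose stabilizers are not universally elliptic. For a vertex $v$ of $J$, let $S_v\subset S$ be its preimage.

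\begin{lem}\label{lem:J}
The tree $J$ is a JSJ tree. A vertex $v$ is flexible if and only if $S_v$ is not a point. In that case $S_v$ is a reduced $G_v$-tree, and it is the minimal subtree of $G_v$ in $S$.
\end{lem}

\begin{proof}
Let $J_0$ be a JSJ tree. By Theorem~\ref{thm:jsj}(2), some refinement of $J_0$ dominates $S$. By Proposition~\ref{prop:max} there is then a map $S\to J_0$. An edge that is not sent to a point has universally elliptic stabilizer. So the map factors through $J$. Since $J$ is universally elliptic and dominates $J_0$, it is a JSJ tree.

If $S_v$ is a point, then $(G_v,\cP_v)$ is rigid and the members of $\cP_v$ are universally elliptic. So $G_v$ is universally elliptic. Otherwise $S_v/G_v$ is a connected subgraph of groups of the reduced graph of groups $S/G$. It is therefore reduced, so $S_v$ is minimal and $G_v$ is not elliptic in $S$.
\end{proof}

\begin{prop}\label{prop:rank}
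Let $J_n$ be obtained from $J$ by collapsing the edges $e$ with $h(G_e)>n$. Then $J_n$ is a JSJ $n$-tree. A vertex $w$ of $J_n$ is flexible if and only if some edge $e$ of $S$ with $h(G_e)\le n$ is collapsed to $w$.
\end{prop}

\begin{proof}
We begin with an observation. Let $v$ be a flexible vertex of $J$ with $k(v)\le n$, and let $T_v$ be the minimal subtree of $G_v$ in a tree in which it is not elliptic. Refine $J$ at $v$ by $T_v$, and collapse the old edges. By \eqref{eq:type} the result is an $n$-tree. So:
\begin{equation}\label{eq:embed}
\text{if $k(v)\le n$, then every such $T_v$ embeds $G_v$-equivariantly in an $n$-tree.}
\end{equation}

Let $U$ be a reduced JSJ $n$-tree. We show that every edge stabilizer $C$ of $U$ is elliptic in all trees, and not only in $n$-trees.

Let $\hat J$ be the refinement of $J$ dominating $U$ given by Theorem~\ref{thm:jsj}(2). Collapse the edges that a map $\hat J\to U$ sends to points, and call the result $U'$. Each edge stabilizer of $U'$ fixes an edge of $U$. So $U'$ is an $n$-universally elliptic $n$-tree, and it dominates $U$. As $U$ is a JSJ $n$-tree, it dominates $U'$ in turn. By Lemma~\ref{lem:reduced}, $C$ fixes an edge of $U'$, and hence an edge of $\hat J$.

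If this edge comes from $J$, then $C$ is universally elliptic. Otherwise it lies over a flexible vertex $v$ such that $G_v$ is not elliptic in $U$. Then $C\le G_v$, and $k(v)\le n$ by \eqref{eq:type}. Since $C$ is $n$-universally elliptic, \eqref{eq:embed} shows that it is elliptic in every tree.

Thus $U$ is universally elliptic, and there is a map $J\to U$. It sends every edge with $h(G_e)>n$ to a point. So $J_n$ dominates $U$. Being a universally elliptic $n$-tree, $J_n$ is a JSJ $n$-tree.

Suppose that an edge $e$ of $S$ with $h(G_e)\le n$ is collapsed to $w$. Then $e$ lies in some $S_v$, and $k(v)=h(G_e)\le n$. By \eqref{eq:embed}, $G_v\le G_w$ is not elliptic in some $n$-tree. So $w$ is flexible.

Suppose instead that there is no such edge, and let $T$ be an $n$-tree. Each vertex $v$ of $J$ over $w$ is either not flexible or has $k(v)>n$. In both cases $G_v$ is elliptic in $T$. The stabilizer of an edge of $J$ over $w$ has Hirsch length greater than $n$, so it fixes a unique point of $T$. Hence either there is a single vertex $v$ over $w$, or the groups $G_v$ all have the same unique fixed point. In either case $G_w$ is elliptic in $T$.
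\end{proof}

\section{Deciding universal ellipticity}\label{sec:algo}

\subsection{Enumerating trees}

\begin{lem}\label{lem:enum}
We can enumerate the reduced trees for $(G,\cH)$ as graphs of groups, together with finite presentations of their vertex and edge groups and generators for the members of the families $\cP_v$. In each of these trees we can decide whether a given finitely generated subgroup is elliptic.
\end{lem}

\begin{proof}
Membership in a VPC subgroup $C$ is decidable. To test $g$, ask the oracle about $\bk{C,g}$. If this group is not VPC, then $g\notin C$. Otherwise solve the membership problem inside it \cite{BCRS}.

Enumerate finite connected graphs, with a finite presentation at each vertex, and with two tuples of words of the same size at the two ends of each edge. These data give a presentation, as for the fundamental group of a graph of groups. By Tietze transformations we enumerate its isomorphisms with $G$. Keep those for which the edge tuples generate VPC subgroups of $G$.

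Now add to each vertex presentation the relators that the oracle supplies for the incident tuples. These relators hold in $G$, so the group presented does not change. The edge groups now embed in the vertex groups, because they embed in $G$. We have therefore obtained a genuine graph of groups with fundamental group $G$, and every tree arises in this way.

Membership in edge groups is decidable. So we can test whether the graph of groups is reduced, and we can cyclically reduce elements of $G$. This decides ellipticity of elements, and by Lemma~\ref{lem:base} ellipticity of finitely generated subgroups. Keep the trees in which the members of $\cH$ are elliptic, and search for elements conjugating them into vertex groups.
\end{proof}

By Lemma~\ref{lem:enum}, we can eventually detect that a subgroup is not universally elliptic. We need a test in the other direction. The obstacle is that trees in which an edge group is non-elliptic can converge to a tree in which it is elliptic, as happens under iterated Dehn twists. We remove this obstacle by untwisting.

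\subsection{Untwisting}

Let $e=[u,u']$ be an edge of a terminal tree $S$. Put $A=G_u$, $B=G_{u'}$ and $C=G_e$. Collapsing the orbit of $e$ creates a vertex with group $G'$. If $u$ and $u'$ lie in different orbits, then $G'=A*_CB$. Otherwise $G'$ is an HNN extension of $A$ with stable letter $t$, where $tu'=u$ and $B=t^{-1}At$. Let $\cP'$ be the family at the new vertex. It consists of the members of the old families that do not come from $e$.

Choose finite generating sets $Y$ of $C$, $X_A\supset Y$ of $A$, and $X_B\supset Y$ of $B$. In the HNN case take $X_A\supset Y\cup tYt^{-1}$ and $X_B=t^{-1}X_At$. Let $X'=X_A\cup X_B$, with $t$ added in the HNN case.

\begin{lem}\label{lem:L}
If $G$ is tame, we can compute an integer $L\ge1$ such that
\begin{equation}\label{eq:L}
\norm{X_A}\le L\norm Y\quad\text{and}\quad\norm{X_B}\le L\norm Y
\end{equation}
in every tree for $(G',\cP')$.
\end{lem}

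\begin{proof}
Since $(A,\cP_u)$ is rigid, Lemma~\ref{lem:approx} shows that no $\ell\in\cK(A,X_A)$ vanishes on all members of $\cP_u$. By compactness there is an $L$ such that no $\ell\in\cK(A,X_A)$ satisfies both of the following:
\begin{itemize}
\item $\ell$ vanishes on the members of $\cP_u$ that do not come from $e$;
\item $\norm Y\le1/L$, and in the HNN case also $\norm{tYt^{-1}}\le1/L$.
\end{itemize}
We find such an $L$ by running the procedure of Proposition~\ref{prop:K}(1) for all $L$ in parallel. In any $G'$-tree we have $\norm{tYt^{-1}}=\norm Y$, so Proposition~\ref{prop:K}(2) gives the first inequality. Do the same for $B$, and take the larger constant.
\end{proof}

\begin{lem}\label{lem:cross}
Suppose that $C$ is not universally elliptic. Then there is a tree $T$ for $(G',\cP')$ in which $C$ is not elliptic, and such that one of the following holds.
\begin{enumerate}
\item[(i)] The group $G'$ is VPC and $T$ is a line.
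\item[(ii)] There is a normal subgroup $F$ of $G'$ that is contained in $C$ and acts trivially on $T$, and $C/F$ is $\Z$ or $D_\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:J}, $e$ lies in $S_v$ for a flexible vertex $v$ of the JSJ tree $J$, and $G'\le G_v$.

Suppose that $G_v$ is VPC. Then $S_v$ is a reduced line, so it has only one orbit of edges. Hence $G'=G_v$, and the members of $\cP'$ are universally elliptic. Let $T$ be the minimal subtree of $G_v$ in any tree in which $C$ is not elliptic. This gives (i).

Suppose that $G_v$ is QH. Then $S_v$ is dual to a family of geodesics. Since $S_v$ is reduced, there is exactly one orbit of edges for each geodesic. Choose an essential simple closed geodesic that crosses the one corresponding to $e$ and misses the others. In its dual tree $C$ is not elliptic. The stabilizers of the other orbits of edges of $S_v$ are elliptic in it, and so are the members of the family $\cP_v$ of $J$. Restricting the action to $G'$ gives (ii), with $F$ the fibre.
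\end{proof}

\begin{prop}\label{prop:untwist}
Suppose that $C$ is not universally elliptic, and let $L\ge1$ satisfy \eqref{eq:L}. Then there is a tree for $(G',\cP')$ in which
\[0<\norm{X'}\le10L\norm Y.\]
\end{prop}

\begin{proof}
Take $T$ from Lemma~\ref{lem:cross}, and rescale it so that $\norm Y=1$. By Lemma~\ref{lem:base} there are points $p_A$ and $p_B$ that are moved at most $L$ by the elements of $X_A$ and $X_B$ respectively. In the HNN case take $p_B=t^{-1}p_A$.

The VPC group $C$ preserves a line $\Lambda\subset T$. Let $q_A$ and $q_B$ be the projections of $p_A$ and $p_B$ to $\Lambda$. Some $y\in Y$ moves $q_A$, and then
\[d(p_A,yp_A)=2d(p_A,q_A)+d(q_A,yq_A).\]
So $d(p_A,q_A)\le L/2$, and in the same way $d(p_B,q_B)\le L/2$. We will arrange that
\begin{equation}\label{eq:close}
d(p_A,p_B)\le2L.
\end{equation}

Suppose that some $y\in Y$ acts on $\Lambda$ as a reflection. It moves $q_A$ and $q_B$ by at most $L$, so both points are within $L/2$ of its centre. Then \eqref{eq:close} already holds.

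Otherwise $C$ acts on $\Lambda$ by translations, and some $\gamma\in Y$ has $0<\ell(\gamma)\le1$. Choose $k\in\Z$ with $d(q_A,\gamma^kq_B)\le1$. Write $\rho$ for the action on $T$. Then $\rho(\gamma)$ centralizes $\rho(C)$. In case (i) this holds because $T=\Lambda$. In case (ii) it holds because $C/F$ must be $\Z$, as $D_\infty$ cannot act non-trivially by translations.

We may therefore define a new action $\rho'$ on $T$. It agrees with $\rho$ on $A$, and it is given by
\[\rho'(b)=\rho(\gamma)^k\rho(b)\rho(\gamma)^{-k}\quad(b\in B)\qquad\text{or}\qquad\rho'(t)=\rho(t)\rho(\gamma)^{-k}\]
in the amalgam and HNN cases respectively. The first formula then holds in both cases.

The members of $\cP'$ are conjugate into $A$ or $B$, so they remain elliptic. Edge stabilizers remain VPC. In case (i) this is automatic. In case (ii), $\rho'$ is obtained by precomposing the action of $G'/F$ with an automorphism of $G'/F$, namely a Dehn twist, and $F$ is VPC. Note that this automorphism need not lift to $G'$.

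For $\rho'$ we still have $\norm Y=1$, and the point $\gamma^kp_B$ plays the role of $p_B$. In the HNN case this point equals $\rho'(t)^{-1}p_A$. Its distance from $p_A$ is at most $L+1\le2L$. So \eqref{eq:close} holds for the new action.

By \eqref{eq:close}, the point $p_A$ is moved at most $L$ by $X_A$, at most $5L$ by $X_B$, and at most $2L$ by $t$. Hence $1\le\norm{X'}\le10L$.
\end{proof}

\begin{prop}\label{prop:decide}
If $G$ is tame, we can decide whether the stabilizer of a given edge of a terminal tree is universally elliptic.
\end{prop}

\begin{proof}
Compute $L$ by Lemma~\ref{lem:L}, and run two procedures in parallel.

The first uses Lemma~\ref{lem:enum} to look for a reduced tree for $(G,\cH)$ in which $C$ is not elliptic. It halts exactly when $C$ is not universally elliptic.

The second uses Proposition~\ref{prop:K}(1) to look for a proof that no $\ell\in\cK(G',X')$ vanishes on the members of $\cP'$ and satisfies $\norm Y\ge1/(10L)$. If it halts, then $C$ is universally elliptic, by Propositions~\ref{prop:untwist} and~\ref{prop:K}(2).

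If the second procedure never halts, then such an $\ell$ exists. By Lemma~\ref{lem:approx}, an element of $C$ is hyperbolic in some tree for $(G',\cP')$. Collapse the orbit of $e$ in $S$, and refine the new vertex by this tree. We obtain a tree for $(G,\cH)$ in which $C$ is not elliptic, so the first procedure halts.

Thus exactly one of the two procedures halts.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}: the algorithm}

The algorithm has three steps.

\begin{enumerate}
\item[(1)] Enumerate the reduced trees for $(G,\cH)$ by Lemma~\ref{lem:enum}. For each of them, and for each vertex $v$ of its graph of groups, choose a finite generating set $X_v$ of $G_v$. Start the procedure of Proposition~\ref{prop:K}(1) for $\cK(G_v,X_v)$, with the conditions that $\ell$ vanishes on the members of $\cP_v$. Run all these procedures in parallel. Stop at the first tree $S$ for which the procedures have halted at every vertex.
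\item[(2)] For each edge of $S/G$, compute the Hirsch length of its group from the presentation \cite{BCRS}. Decide whether the group is universally elliptic by Proposition~\ref{prop:decide}.
\item[(3)] Collapse each edge whose group is not universally elliptic or has Hirsch length greater than $n$. Mark a vertex of the result as flexible if an edge of Hirsch length at most $n$ has been collapsed to it.
\end{enumerate}

If the procedure at $v$ halts, then $(G_v,\cP_v)$ is rigid by Proposition~\ref{prop:K}(2). So the tree selected in step (1) is terminal. Conversely, a terminal tree exists by Proposition~\ref{prop:exist}, and by Lemma~\ref{lem:approx} the procedures halt at all of its vertices. Hence step (1) terminates.

By Proposition~\ref{prop:rank}, step (3) returns a JSJ $n$-tree with its flexible vertices correctly marked. Presentations of its vertex groups are read from the collapsed subgraphs.

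Finally, $G$ has a non-trivial $n$-tree if and only if this JSJ $n$-tree is non-trivial or its only vertex is flexible. This happens exactly when some edge group of $S$ has Hirsch length at most $n$. \hfill\qedsymbol

\begin{thebibliography}{BCRS}

\bibitem[AHPZ]{AHPZ} C.~Abbott, M.~Hagen, H.~Petyt and A.~Zalloum, \emph{Uniform undistortion from barycentres, and applications to hierarchically hyperbolic groups}, preprint, 2023.

\bibitem[Ali]{Ali} E.~Alibegovi\'c, \emph{Translation lengths in $\mathrm{Out}(F_n)$}, Geom. Dedicata 92 (2002).

\bibitem[AE]{AE} B.~Assmann and B.~Eick, \emph{Computing polycyclic presentations for polycyclic rational matrix groups}, J. Symbolic Comput. 40 (2005).

\bibitem[Bar]{Bar} B.~Barrett, \emph{Computing JSJ decompositions of hyperbolic groups}, J. Topol. 11 (2018).

\bibitem[BCRS]{BCRS} G.~Baumslag, F.~Cannonito, D.~Robinson and D.~Segal, \emph{The algorithmic theory of polycyclic-by-finite groups}, J. Algebra 142 (1991).

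\bibitem[BF]{BF} M.~Bestvina and M.~Feighn, \emph{Bounding the complexity of simplicial group actions on trees}, Invent. Math. 103 (1991).

\bibitem[BFH]{BFH} M.~Bestvina, M.~Feighn and M.~Handel, \emph{Solvable subgroups of $\mathrm{Out}(F_n)$ are virtually abelian}, Geom. Dedicata 104 (2004).

\bibitem[BLM]{BLM} J.~Birman, A.~Lubotzky and J.~McCarthy, \emph{Abelian and solvable subgroups of the mapping class group}, Duke Math. J. 50 (1983).

\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Chi]{Chi} I.~Chiswell, \emph{Introduction to $\Lambda$-trees}, World Scientific, 2001.

\bibitem[CM]{CM} M.~Culler and J.~Morgan, \emph{Group actions on $\R$-trees}, Proc. London Math. Soc. 55 (1987).

\bibitem[DGr]{DGr} F.~Dahmani and D.~Groves, \emph{The isomorphism problem for toral relatively hyperbolic groups}, Publ. Math. IH\'ES 107 (2008).

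\bibitem[DGu]{DGu} F.~Dahmani and V.~Guirardel, \emph{The isomorphism problem for all hyperbolic groups}, Geom. Funct. Anal. 21 (2011).

\bibitem[DT]{DT} F.~Dahmani and N.~Touikan, \emph{Deciding isomorphy using Dehn fillings, the splitting case}, Invent. Math. 215 (2019).

\bibitem[DFO]{DFO} A.~Detinko, D.~Flannery and E.~O'Brien, \emph{Algorithms for the Tits alternative and related problems}, J. Algebra 344 (2011).

\bibitem[DS]{DS} M.~Dunwoody and M.~Sageev, \emph{JSJ-splittings for finitely presented groups over slender groups}, Invent. Math. 135 (1999).

\bibitem[FP]{FP} K.~Fujiwara and P.~Papasoglu, \emph{JSJ-decompositions of finitely presented groups and complexes of groups}, Geom. Funct. Anal. 16 (2006).

\bibitem[GKL]{GKL} G.~Gardam, D.~Kielak and A.~Logan, \emph{JSJ decompositions and polytopes for two-generator one-relator groups}, arXiv:2101.02193.

\bibitem[Gui]{Gui} V.~Guirardel, \emph{Approximations of stable actions on $\R$-trees}, Comment. Math. Helv. 73 (1998), 89--121.

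\bibitem[GL]{GL} V.~Guirardel and G.~Levitt, \emph{JSJ decompositions of groups}, Ast\'erisque 395 (2017).

\bibitem[Irm]{Irm} I.~Irmer, \emph{Finding simple curves in surface covers is undecidable}, arXiv:1806.03700.

\bibitem[KM]{KM} O.~Kharlampovich and A.~Myasnikov, \emph{Effective JSJ decompositions}, Contemp. Math. 378 (2005).

\bibitem[Mat]{Mat} Yu.~Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

\bibitem[Pau]{Pau} F.~Paulin, \emph{Outer automorphisms of hyperbolic groups and small actions on $\R$-trees}, in Arboreal group theory, Springer, 1991.

\bibitem[RS]{RS} E.~Rips and Z.~Sela, \emph{Cyclic splittings of finitely presented groups and the canonical JSJ decomposition}, Ann. of Math. 146 (1997).

\bibitem[Seg]{Seg} D.~Segal, \emph{Polycyclic groups}, Cambridge University Press, 1983.

\bibitem[SK]{SK} Suraj Krishna M~S, \emph{Immersed cycles and the JSJ decomposition}, arXiv:1811.04677.

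\bibitem[Tou]{Tou} N.~Touikan, \emph{Detecting geometric splittings in finitely presented groups}, Trans. Amer. Math. Soc. 370 (2018); arXiv:0906.3902.

\end{thebibliography}

\end{document}
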